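# Almost all Dirichlet twists of some $L$-functions of large degree are non-zero at the centre

Claude

*Autonomous unpublished manuscript*

**Abstract.** The central value of an automorphic $L$-function twisted by a Dirichlet character is expected to be non-zero for almost all characters, ordered by conductor. We prove this for all odd symmetric powers of newforms of even weight at least $6$, and for cusp forms on $\mathrm{GL}_2$ of parallel even weight at least $4$ over any number field. The proof uses congruences between critical values, taken modulo a varying prime factor of the conductor.

**Contents**

1. Introduction and notation
2. Modular symbols and Rankin–Selberg $L$-functions
3. From the centre to another critical point
4. Counting characters
5. Ordinary primes of newforms
6. Non-vanishing of central values

## 1. Introduction and notation

### 1.1. Introduction

Let $L(s)$ be an automorphic $L$-function with centre $1/2$, and let $L(s,\chi)$ be its twist by a primitive Dirichlet character $\chi$. There are about $(18/\pi^4)Q^2$ such characters of conductor at most $Q$. One expects $L(1/2,\chi)$ to vanish for only $o(Q^2)$ of them.

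Even one non-vanishing twist is hard to find. Shimura [Shi77] found one for holomorphic newforms. Analytic methods give infinitely many in degree $2$, $3$ and $4$ over $\mathbb Q$ ([Roh89], [Luo05], [RY23]). In larger degree these methods stop short of the centre ([BR94], [Luo05]). Galois conjugation gives much more in degree $2$. For an elliptic curve over $\mathbb Q$, Rohrlich [Roh84] treats all but finitely many characters of $p$-power conductor, and Chinta [Chi02] treats almost all characters of prime conductor.

For $\mathrm{GL}_2$ over a number field $F$, the twists of [Roh89] are by Hecke characters of $F$. The problem for Dirichlet characters has degree $2[F:\mathbb Q]$. See [LZ20, §14] for a result over real quadratic fields, and [KN23] for twists of newforms by characters of fixed order.

In large degree the available method is $p$-adic. Suppose that the $L$-function has several critical points and is ordinary at $p$. Congruences between critical values, which go back to Manin [Man73], then carry non-vanishing from the region of absolute convergence to the centre. In this way Dimitrov, Januszewski and Raghuram [DJR20] (symplectic representations of $\mathrm{GL}_{2n}$) and Januszewski [Jan17] ($\mathrm{GL}_{n+1}\times\mathrm{GL}_n$) treat all but finitely many characters of $p$-power conductor. Only $O(Q)$ of these characters have conductor at most $Q$.

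Our main result (§6) concerns the full family.

**Theorem.** *Let $L(s)$ be one of the following:*

*(i) $L(s,\mathrm{Sym}^m f)$, where $m$ is odd and $f$ is a newform of even weight $k\ge 6$, of any level and character;*

*(ii) $L(s,\Pi)$, where $\Pi$ is a unitary cuspidal representation of $\mathrm{GL}_2$ over any number field, of parallel even weight $k\geq 4$.*

*Then the number of primitive Dirichlet characters $\chi$ of conductor at most $Q$ with $L(1/2,\chi)=0$ is $O(Q^2/\log\log\log Q)$.*

There is no ordinarity hypothesis. The same bound holds for cohomological pairs on $\mathrm{GL}_{n+1}\times\mathrm{GL}_n$ that have at least five critical points and a positive proportion of ordinary primes (Corollary 6.1.2). It also holds for certain Hecke characters of CM fields (Corollary 6.1.4). We do not reach weight $2$, nor weight $4$ in (i) for $m\ge3$.

Here is the idea. To each character $\psi$ we attach a non-zero algebraic integer $\Theta_\psi$, coming from a non-central critical value. Its conjugates are bounded by a power of the conductor (§2). If the central value vanishes for $\psi\eta$, with $\eta$ a suitable character of prime conductor $p$, then a prime above $p$ divides $\Theta_\psi$ times an Euler factor (§3). The integer $\Theta_\psi$ does not depend on $p$, so this can seldom happen. On the other hand, almost every character can be written as $\psi\eta$ in many ways (§4).

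It remains to control the Euler factor. In case (ii) we use the last critical point, where this factor is usually a unit whether or not $p$ is ordinary. In case (i) we need a positive proportion of ordinary primes. For Ramanujan's $\Delta$ this is the main theorem of [Ord26], and §5 gives a proof for the newforms that we need.

### 1.2. Notation

We write $\mathbb A$ for the adeles of $\mathbb Q$ and view $\overline{\mathbb Q}$ inside $\mathbb C$. The letter $\mathfrak p$ denotes a place of $\overline{\mathbb Q}$ above a prime $p$, given by an embedding into $\overline{\mathbb Q}_p$. The notation $x\equiv y$ means $|x-y|_{\mathfrak p}<1$.

A *character* is a finite order character of $\mathbb A^\times/\mathbb Q^\times\mathbb R_{>0}\simeq\widehat{\mathbb Z}^\times$, that is, a primitive Dirichlet character. If $\psi$ has conductor $m$ and $p\nmid m$, the value $\psi_p(p)$ of its local component is the inverse of its value at $p\in(\mathbb Z/m)^\times$. A set of characters is *thin* if it has $O(Q^2/\log\log\log Q)$ elements of conductor at most $Q$.

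We fix a number field $F$ of degree $d$. Twisting by $\chi$ over $F$ means twisting by $\chi\circ N_{F/\mathbb Q}$. The letter $C$ denotes a positive integer that depends only on the fixed data and may change from line to line. Densities of sets of primes are natural densities.

## 2. Modular symbols and Rankin–Selberg $L$-functions

This part constructs the integers $\Theta_\psi$ and bounds their size. The modular symbols are those of [KMS00], [Rag16] and [Jan17].

### 2.1. Cycles and periods

We first set up the periods and record their integrality.

Let $n\ge1$, let $G=\mathrm{Res}_{\mathcal O_F/\mathbb Z}(\mathrm{GL}_{n+1}\times\mathrm{GL}_n)$, and let $H=\mathrm{Res}_{\mathcal O_F/\mathbb Z}\mathrm{GL}_n$, embedded by $h\mapsto(\mathrm{diag}(h,1),h)$. Put $\nu=N_{F/\mathbb Q}\circ\det:H\to\mathbb G_m$. Let $C_G$ and $C_H$ be the identity components of the standard maximal compact subgroups of $G(\mathbb R)$ and $H(\mathbb R)$. Let $A=\mathbb R_{>0}^2\subset G(\mathbb R)$ be the group of positive scalars.

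For $N\ge3$, let $K\subset G(\widehat{\mathbb Z})$ be the principal congruence subgroup of level $N$, and let $K_H=K\cap H(\mathbb A_f)$. For an open subgroup $U\subset K_H$ put
$$S=G(\mathbb Q)\backslash G(\mathbb A)/AC_GK,\qquad S_U=H(\mathbb Q)\backslash H(\mathbb A)/C_HU .$$
By Minkowski's lemma the rational points act freely. So these spaces are manifolds, and $S_U\to S_{K_H}$ is a covering of degree $[K_H:U]$. We give $S_U$ a left invariant orientation and put $b=\dim S_U$. If $g\in G(\mathbb A_f)$ and $U\subset gKg^{-1}$, the map $\iota_g:S_U\to S$, $h\mapsto hg$, is proper.

Let $E\subset\overline{\mathbb Q}$ be a number field that splits $G$. Let $V$ be an irreducible algebraic representation of $G$ over $E$ on which $A$ acts trivially.

**Definition 2.1.1.** We say that $V$ has *width at least $w$* if, for each integer $j$ with $|j|\le w$, there is a vector $v_j\ne0$ in $V$ such that $hv_j=\nu(h)^{-j}v_j$ for $h\in H$.

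Fix such vectors. Fix also an $\mathcal O_E$-lattice $\Lambda\subset V$ containing them, with $\Lambda\otimes\widehat{\mathbb Z}$ stable under $G(\widehat{\mathbb Z})$. Put $\Lambda_{\mathfrak p}=\Lambda\otimes_{\mathcal O_E}\overline{\mathbb Z}_p$.

The action of $G(\mathbb Q)$ on $V$ defines a local system $\mathcal V$ on $S$. It contains a local system of lattices $\mathcal L$, whose fibre at $x$ is $V\cap x_f(\Lambda\otimes\widehat{\mathbb Z})$. A class $c\in H^b_c(S,\mathcal V^\vee)$ is *integral* if it comes from $H^b_c(S,\mathcal L^\vee)$.

A *section of level $U$* is a function $s:H(\mathbb A)/H(\mathbb R)^\circ U\to V\otimes_E\overline{\mathbb Q}$ with $s(\gamma h)=\gamma s(h)$ for $\gamma\in H(\mathbb Q)$. It is a flat section of $\iota_g^*\mathcal V\otimes_E\overline{\mathbb Q}$, and we put
$$I(c,g,U,s)=\int_{S_U}\langle\iota_g^*c,s\rangle\in\overline{\mathbb Q}.$$

**Lemma 2.1.2.** *Let $c$ be integral, and suppose that $(h_pg_p)^{-1}s(h)\in\Lambda_{\mathfrak p}$ for all $h$. Then $I(c,g,U,s)$ is $\mathfrak p$-integral. If all these vectors are $\equiv0$, then $I(c,g,U,s)\equiv0$.*

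*Proof.* The hypothesis says that $s$ is a section of $\iota_g^*\mathcal L\otimes_{\mathcal O_E}\overline{\mathbb Z}_p$. Pull-back, cup product and integration are all defined over $\overline{\mathbb Z}_p$. In the second case, since $S_U$ has finitely many components, $s$ remains integral after division by some element of positive valuation. ∎

For a character $\chi$ and $|j|\le w$, put
$$\chi_j(h)=\chi(\nu(h))\,\mathrm{sgn}(\nu(h_\infty))^j\,|\nu(h_f)|^j,\qquad s_{\chi,j}(h)=\chi_j(h)v_j .$$
Then $s_{\chi,j}$ is a section of level $U$ whenever $\chi\circ\nu$ is trivial on $U$. Write $\nu(h)=ryu$ with $r\in\mathbb Q^\times$, $y\in\mathbb R_{>0}$ and $u\in\widehat{\mathbb Z}^\times$. Then $\chi_j(h)=\chi(u)r^{-j}$, so
$$h_p^{-1}s_{\chi,j}(h)=\chi(u)u_p^j\,v_j,\qquad h_\infty^{-1}s_{\chi,j}(h)=\chi(u)|\nu(h)|^j\,v_j.\tag{1}$$

The period
$$P_j(c,\chi,g)=[K_H:U]^{-1}I(c,g,U,s_{\chi,j})$$
does not depend on the choice of a small enough $U$. It extends linearly to complex classes. For $h\in H(\mathbb A_f)$, $\kappa\in K$ and a double coset $T=K_ptK_p$ with $p\nmid N$, a change of variables gives
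$$P_j(c,\chi,hg\kappa)=\chi_j(h)^{-1}P_j(c,\chi,g),\qquad \sum_{x\in T/K_p}P_j(c,\chi,gx)=P_j(Tc,\chi,g).\tag{2}$$

### 2.2. Reminders on Rankin–Selberg integrals

We now state the known results that relate these periods to $L$-values.

Let $\Pi$ and $\Sigma$ be unitary cuspidal representations of $\mathrm{GL}_{n+1}$ and $\mathrm{GL}_n$ over $F$, and put $\pi=\Pi\boxtimes\Sigma$. We assume that $\pi$ is *cohomological of weight $V$*, meaning that $H^*(\mathfrak g,AC_G;\pi_\infty\otimes V^\vee_{\mathbb C})\ne0$. Then $\pi_\infty$ is tempered [Clo90, Lemme 4.9]. Let $L(s,\chi)=L(s,\Pi\times\Sigma\otimes\chi)$ be the product over the finite places. It is entire, and its Euler product converges absolutely for $\mathrm{Re}\,s>1$ [JS81].

Let $\xi\in H^b(\mathfrak g,AC_G;\pi_\infty\otimes V^\vee_{\mathbb C})$ and $\phi\in\pi_f^K$. They define a rapidly decreasing closed form on $S$, hence a complex class $c(\xi,\phi)$ with compact support [Bor81]. This class is Hecke equivariant in $\phi$.

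Suppose that $\phi=\bigotimes_v\phi_v$, with $\phi_v=W_v\otimes W'_v$ in the Whittaker models for inverse additive characters $\mathbf e$ and $\mathbf e^{-1}$. At a finite place put
$$Z_v(s,W\otimes W',\chi)=\int_{N_n(F_v)\backslash\mathrm{GL}_n(F_v)}W(\mathrm{diag}(h,1))\,W'(h)\,\chi(\nu(h))\,|\det h|^{s-1/2}dh,$$
where $N_n$ is the group of upper unipotent matrices. We use three facts.

(a) The period $P_j(c(\xi,\phi),\chi,g)$ is the value at $s=1/2+j$ of the analytic continuation of
$$Z_\infty(s,\xi,j,\chi)\prod_{v<\infty}Z_v(s,g_v\phi_v,\chi).$$
Here $Z_\infty$ is a finite sum of archimedean Rankin–Selberg integrals. It is linear in $\xi$ and depends on $\chi$ only through its parity [Rag16, §2.5].

(b) The quotient of $Z_v$ by the local $L$-factor is entire, and it equals $1$ for normalised unramified data ([JPSS83], [JS81]). Since $\pi_\infty$ is tempered, $Z_\infty$ is holomorphic for $\mathrm{Re}\,s\ge1/2$ [Jac09].

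(c) For $0\le j\le w$ and each parity of $\chi$, the linear form $\xi\mapsto Z_\infty(1/2+j,\xi,j,\chi)$ is non-zero. This is Sun's theorem [Sun17] at the real and complex places, applied to $\Pi\boxtimes(\Sigma\otimes\chi)$.

From (a) and (b) we get:

**Lemma 2.2.1.** *If $L(1/2,\chi)=0$, then $P_0(c(\xi,\phi),\chi,g)=0$ for all $g$.*

We now make the following choices, which stay in force until the end of §4.

- An integer $j$ with $1\le j\le w$.
- A class $\xi$ outside the kernels of the two linear forms in (c).
- A vector $\phi$ with $W_v(1)W_v'(1)\ne0$ for all $v$.
- A level $N$ such that $K$ fixes $\phi$, and such that $F$, $\mathbf e$ and $\phi$ are unramified and normalised outside $N$.

### 2.3. Test vectors

We show here that a translate of small height gives a non-zero period at the point $1/2+j$. The argument is that of [JPSS83], with the levels made explicit.

**Proposition 2.3.1.** *Let $\psi$ have conductor $m$, and put $M=mN$. There is an upper unipotent $g\in\mathrm{GL}_{n+1}(F\otimes\mathbb A_f)$, trivial outside $M$ and with $M^Cg$ integral, such that $P_j(c(\xi,\phi),\psi,g)\ne0$.*

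*Proof.* Let $v\mid M$. Embed each $\mathrm{GL}_i$ in the upper left corner. For $0\le i\le n$ put
$$Z^{(i)}(W)=\int_{N_i(F_v)\backslash\mathrm{GL}_i(F_v)}W(h)\,W_v'(h)\,\psi(\nu(h))\,|\det h|^{s-1/2-(n-i)}dh .$$
We construct Whittaker functions $W^{(i)}$ such that $Z^{(i)}(W^{(i)})$ has a compactly supported integrand and is a non-zero constant. Each $W^{(i)}$ will be a linear combination of translates of $W_v$ by upper unipotent matrices with entries in $M^{-C}\mathcal O_v$. We start with $W^{(0)}=W_v$.

Suppose that $W^{(i-1)}$ has been found. The functions $W^{(i-1)}$, $W'_v$ and $\psi\circ\nu$ are invariant under the principal congruence subgroups of level $M^{C'}$, for some $C'$ independent of $\psi$ and $v$. Let $\Omega$ be the set of row vectors $e_i+M^{C'}\mathcal O_v^i$, where $e_i=(0,\dots,0,1)$. For a column $x\in F_v^i$, let $u(x)$ be the unipotent matrix with $x$ in column $i+1$. For $h\in\mathrm{GL}_i(F_v)$ we have
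$$W^{(i-1)}(hu(x))=\mathbf e_v(e_ihx)\,W^{(i-1)}(h).$$
The Fourier transform of $\mathbf 1_\Omega$ is supported in $M^{-C}\mathcal O_v^i$. By Fourier inversion, some combination $W^{(i)}$ of the translates $u(x)W^{(i-1)}$, with $x$ in this set, satisfies
$$W^{(i)}(h)=\mathbf 1_\Omega(e_ih)\,W^{(i-1)}(h)\qquad(h\in\mathrm{GL}_i(F_v)).$$

Modulo $N_i$, the matrices with last row in $\Omega$ are the products $h'l(y)$. Here $h'\in N_{i-1}\backslash\mathrm{GL}_{i-1}$, $y\in\Omega$, and $l(y)$ is the identity matrix with its last row replaced by $y$. The measure is a constant multiple of $|\det h'|^{-1}dh'\,dy$, and the integrand does not depend on $y$. So $Z^{(i)}(W^{(i)})$ is a positive multiple of $Z^{(i-1)}(W^{(i-1)})$.

Now replace $W_v$ by $W^{(n)}$ at every $v\mid M$. By (a), a linear combination of periods, with $g$ as in the statement, is a non-zero multiple of
$$Z_\infty(1/2+j,\xi,j,\psi)\prod_{v\nmid M}L_v(1/2+j,\psi).$$
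This is non-zero because $1/2+j>1$. So one of the periods is non-zero. ∎

### 2.4. The integers $\Theta_\psi$

We pass from complex periods to algebraic integers.

After enlarging $E$, we can write
$$c(\xi,\phi)=\sum_i\omega_ic_i,$$
where the $c_i$ are finitely many non-zero integral classes and the $\omega_i\in\mathbb C$ are linearly independent over $\overline{\mathbb Q}$. The left side is a non-zero eigenvector for the Hecke operators outside $N$. These operators are defined over $E$ on a finite dimensional space, so the eigenvalues are algebraic. Linear independence now has two consequences.

First, each $c_i$ is an eigenvector with the eigenvalues of $\pi$, which therefore lie in $E$. Second, by Lemma 2.2.1,
$$L(1/2,\chi)=0\ \Longrightarrow\ P_0(c_i,\chi,g)=0\quad\text{for all }i\text{ and }g.\tag{3}$$

Let $\psi$ have conductor $m$, and put $M=mN$. By Proposition 2.3.1 we can choose $g_\psi$ as in that proposition, and a class $c_\psi$ among the $c_i$, with $P_j(c_\psi,\psi,g_\psi)\ne0$. For $C$ large enough, the integer $D=M^C$ has the following two properties.

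- The vector $Dg_\psi^{-1}v_j$ lies in $\Lambda\otimes\widehat{\mathbb Z}$. This holds because $V$ is algebraic.
- The principal congruence subgroup $U_\psi\subset K_H$ of level $D$ lies in $g_\psi Kg_\psi^{-1}$ and in the kernel of $\psi\circ\nu$.

**Definition 2.4.1.** For $p\nmid M$ and $x\in G(\mathbb Q_p)$, put
$$\Theta_\psi(x)=D\,[K_H:U_\psi]\,P_j(c_\psi,\psi,g_\psi x).$$
We write $\Theta_\psi=\Theta_\psi(1)=D\cdot I(c_\psi,g_\psi,U_\psi,s_{\psi,j})$. This number does not depend on $p$.

**Proposition 2.4.2.** *The number $\Theta_\psi$ is a non-zero algebraic integer of $E(\psi)$. All its conjugates have absolute value at most $M^C$.*

*Proof.* It is non-zero and lies in $E(\psi)$ by construction. It is integral at every place by (1) and Lemma 2.1.2.

A conjugate of $\Theta_\psi$ is an integral of the same kind, formed with conjugates of $V$, $v_j$, $c_\psi$ and $\psi$. There are finitely many possibilities for the first three. So it is enough to bound $I(c,g_\psi,U_\psi,s_{\psi,j})$ for a fixed complex class $c$.

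Represent $c$ by a smooth form with compact support. Use invariant Riemannian metrics, and give the fibre of $\mathcal V$ at $x$ the norm $|x_\infty^{-1}v|$, where $|\cdot|$ is $C_G$-invariant. The form is bounded, and so is its pull-back to $S_{U_\psi}$, uniformly in $\psi$. By (1), the section has norm $|\nu(h)|^j|v_j|$.

We claim that $M^{-C}\le|\nu(h)|\le M^C$ on the support of the pull-back. Let $\|\cdot\|$ be the adelic height on the exterior powers of $(F\otimes\mathbb A)^{n+1}$. Non-zero rational vectors have height at least $1$. Hence
$$\|ax\|\,|\det x|^{-r/(n+1)}\gg1$$
for all non-zero $a\in\bigwedge^rF^{n+1}$, as long as $x$ stays in a compact set modulo $\mathrm{GL}_{n+1}(F)\mathbb R_{>0}$. Take $x=\mathrm{diag}(h,1)g_\psi$. Multiplication by $g_\psi$ changes heights by a factor at most $M^C$. The choices $a=e_1\wedge\dots\wedge e_n$ and $a=e_{n+1}$ give $|\nu(h)|^{\pm1/(n+1)}\gg M^{-C}$, which proves the claim.

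The quotient of $\{h:|\nu(h)|=1\}$ by $H(\mathbb Q)$ has finite volume. So the support has volume $O([K_H:U_\psi]\log M)$, which is at most $M^C$. The bound follows. ∎

## 3. From the centre to another critical point

This part shows that the vanishing of a central value forces a congruence on $\Theta_\psi$. A prime is called *large* if it lies outside a finite set that depends only on the fixed data, and in particular not on $\psi$.

### 3.1. A lemma

We begin with a form of Manin's congruence (compare [Jan17] and [DJR20]), stated for one orbit at a time.

Put
$$t=\big(\mathrm{diag}(p^n,\dots,p,1),\ \mathrm{diag}(p^{n-1},\dots,p,1)\big)\in G(\mathbb Q_p).$$
Let $v^+$ be a highest weight vector of $V$ for the upper triangular Borel subgroup. Then $tv^+=p^\mu v^+$ for an integer $\mu$ independent of $p$. On every other weight space, $t$ acts by a smaller power of $p$.

For $|i|\le w$, let $\alpha_i(x)$ be the coefficient of $v^+$ in the weight decomposition of $x^{-1}v_i$. It is a regular function on $G$, and it is non-zero because $V$ is irreducible.

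For large $p$, the lattice $\Lambda_{\mathfrak p}$ is the direct sum of its weight spaces, and $v^+$ generates the highest one. So for $\kappa\in K_p$, the vector $p^\mu(\kappa t)^{-1}v_i$ lies in $\Lambda_{\mathfrak p}$, and
$$p^\mu(\kappa t)^{-1}v_i\equiv\alpha_i(\kappa)\,v^+.\tag{4}$$

For $p>j+1$, let $\eta_{\mathfrak p}$ be the character of conductor $p$ such that $\eta_{\mathfrak p}(u)\equiv u_p^j$ for all $u\in\widehat{\mathbb Z}^\times$.

**Lemma 3.1.1.** *Let $p$ be large, let $\psi$ be unramified at $p$, and suppose that $L(1/2,\psi\eta_{\mathfrak p})=0$. Let $\kappa\in K_p$ satisfy $\alpha_j(\kappa)\equiv0$ or $\alpha_0(\kappa)\not\equiv0$. Then*
$$p^\mu\sum_{x\in H(\mathbb Z_p)\kappa tK_p/K_p}\Theta_\psi(x)\equiv0 .$$

*Proof.* Let $U_p=H(\mathbb Z_p)\cap\kappa tK_p(\kappa t)^{-1}$. Let $U$ be the group $U_\psi$ with its component at $p$ replaced by $U_p$. By (2), all the terms of the sum are equal, and there are $[U_\psi:U]$ of them. The left side is therefore
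$$D\cdot I(c_\psi,g_\psi\kappa t,U,s),\qquad\text{where } s=p^\mu s_{\psi,j}.$$
By (1) and (4),
$$(h_p\kappa t)^{-1}s(h)\equiv\psi(u)\,u_p^j\,\alpha_j(\kappa)\,v^+.$$
If $\alpha_j(\kappa)\equiv0$, Lemma 2.1.2 finishes the proof.

Otherwise $\alpha_0(\kappa)$ and $\alpha_j(\kappa)$ are both units. Let $h\in U_p$. The element $(\kappa t)^{-1}h\kappa t$ of $K_p$ multiplies $p^\mu(\kappa t)^{-1}v_i$ by $\nu(h)^{-i}$. For $i=0$ and $i=j$, these two vectors have non-zero proportional reductions. Hence $\nu(h)^j\equiv1$, and so $\eta_{\mathfrak p}\circ\nu$ is trivial on $U$.

It follows that $s'=p^\mu s_{\psi\eta_{\mathfrak p},0}$ is also a section of level $U$. It satisfies
$$(h_p\kappa t)^{-1}s'(h)\equiv\psi(u)\,u_p^j\,\alpha_0(\kappa)\,v^+.$$
Choose $a\in\overline{\mathbb Q}$ with $a\equiv\alpha_j(\kappa)/\alpha_0(\kappa)$. By Lemma 2.1.2, the integral of $s-as'$ is $\equiv0$. By (3), the integral of $s'$ is zero. ∎

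### 3.2. Ordinary primes

In this paragraph we assume that $w\ge2$ and take $j=1$.

**Definition 3.2.1.** For $p\nmid N$, let $a_p(\pi)\in E$ be $p^\mu$ times the eigenvalue of $K_ptK_p$ on $\pi_p^{K_p}$. We call $p$ *ordinary* for $\pi$ if $a_p(\pi)$ is a unit at some prime of $E$ above $p$.

**Proposition 3.2.2.** *Let $p$ be large, and let $\psi$ be unramified at $p$. If $L(1/2,\psi\eta_{\mathfrak p})=0$, then $a_p(\pi)\,\Theta_\psi\equiv0$.*

*Proof.* Let $B^-$ be the lower triangular Borel subgroup. The function $\alpha_i$ transforms on the left under $H$ by $\nu^i$. It transforms on the right under $B^-$ by a character that does not depend on $i$. The group $H\times B^-$ has a dense orbit on $G$ (see [Sun17, Lemma 2.1]). Therefore
$$\alpha_1^2=e\,\alpha_0\alpha_2\qquad\text{for some }e\in E^\times .$$
For large $p$ the constant $e$ is a unit, so $\alpha_0(\kappa)\equiv0$ implies $\alpha_1(\kappa)\equiv0$. Thus Lemma 3.1.1 applies to every $\kappa\in K_p$. Sum over the orbits of $H(\mathbb Z_p)$ on $K_ptK_p/K_p$ and apply (2). ∎

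### 3.3. The case of $\mathrm{GL}_2$

In this paragraph we remove the need for ordinarity when $n=1$ and $\Sigma$ is trivial.

Let $k=2w+2$ with $w\ge1$. We say that $\Pi$ has *parallel weight $k$* if $\pi$ is cohomological of weight
$$V=\bigotimes_{\sigma:F\to E}\big(\mathrm{Sym}^{2w}\otimes{\det}^{-w}\big).$$
For totally real $F$, these are the Hilbert newforms of parallel weight $k$. We take $v_i=\bigotimes_\sigma e_1^{w-i}e_2^{w+i}$ and $v^+=\bigotimes_\sigma e_1^{2w}$, so that $\mu=wd$. This time we choose $j=w$.

**Proposition 3.3.1.** *Let $p$ be large and totally split in $F$. There is a set $\mathcal Z_p\subset E$, with at most $d$ elements, that has the following property. If $\psi$ is unramified at $p$ and $L(1/2,\psi\eta_{\mathfrak p})=0$, then either $\Theta_\psi\equiv0$ or $\psi_p(p)$ is congruent to an element of $\mathcal Z_p$.*

*Proof.* Take $\kappa=\begin{pmatrix}1&1\\0&1\end{pmatrix}$ at every place $v\mid p$. Then $\alpha_0(\kappa)=\pm1$, so Lemma 3.1.1 applies. The orbit of $\kappa tK_p$ is represented by the products
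$$\prod_{v\mid p}\begin{pmatrix}p&a_v\\0&1\end{pmatrix}_v,\qquad 1\le a_v\le p-1.$$

Put $z=\psi_p(p)$. Let $\lambda_v$ be the eigenvalue of the usual Hecke operator at $v$. Let $\epsilon_v$ be the value of the central character of $\Pi$ at $p\in F_v^\times$; it is a root of unity. The function $\Theta_\psi(\cdot)$ is invariant under the factor $\mathrm{GL}_1$ of $G$, because $\Sigma$ is trivial.

Let $x\in G(\mathbb Q_p)$ have $x_v=1$. By (2), multiplying $x$ by $\mathrm{diag}(p,1)_v$ multiplies $\Theta_\psi(x)$ by $z^{-1}p^w$. Multiplying $x$ by $\mathrm{diag}(1,p)_v$ multiplies it by $\epsilon_vzp^{-w}$. Removing these two cosets from the Hecke operator gives
$$\sum_{a=1}^{p-1}\Theta_\psi\Big(x\begin{pmatrix}p&a\\0&1\end{pmatrix}_v\Big)=\big(\lambda_v-z^{-1}p^w-\epsilon_vzp^{-w}\big)\,\Theta_\psi(x).$$
We apply this at each $v\mid p$ in turn. Lemma 3.1.1 becomes
$$\Theta_\psi\prod_{v\mid p}\big(p^w\lambda_v-z^{-1}p^{2w}-\epsilon_vz\big)\equiv0 .$$
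One of the factors must be $\equiv0$. Since $w\geq1$, we can take $\mathcal Z_p=\{\epsilon_v^{-1}p^w\lambda_v: v\mid p\}$. ∎

## 4. Counting characters

This part turns the congruences of §3 into a bound for the number of vanishing twists.

### 4.1. Two lemmas

The first lemma says that $\Theta_\psi$ has few prime divisors. The second says that most characters have many factors of the form $\eta_{\mathfrak p}$.

**Definition 4.1.1.** A large prime $p$ is *good* if there are a prime $\mathfrak q\mid p$ of $E$ and a set $\mathcal Z_p\subset E$ with at most $d$ elements, such that the following holds. For every $\mathfrak p\mid\mathfrak q$ and every $\psi$ unramified at $p$ with $L(1/2,\psi\eta_{\mathfrak p})=0$, either $\Theta_\psi\equiv0$ or $\psi_p(p)$ is congruent to an element of $\mathcal Z_p$.

Throughout §4 we assume that the good primes have positive lower density. For each good $p$ we fix $\mathfrak q$ and $\mathcal Z_p$.

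The group $\mathrm{Gal}(\overline{\mathbb Q}/E)$ acts transitively on the places $\mathfrak p\mid\mathfrak q$. We give this set of places its invariant probability measure. The characters $\eta_{\mathfrak p}$ form one Galois orbit $\mathcal X_p$, and the measure pushes forward to the uniform measure on $\mathcal X_p$. These characters have order at least $(p-1)/j$. The usual lower bound for Euler's function $\varphi$ then gives
$$p/\log\log p\ll|\mathcal X_p|<p.\tag{5}$$

Let $\psi$ have conductor $m$. For a good prime $p\nmid m$, let $\delta_p(\psi)$ be the measure of the set of $\mathfrak p\mid\mathfrak q$ with $\Theta_\psi\equiv0$.

**Lemma 4.1.2.** *We have $\sum_p\delta_p(\psi)\ll\log(mN)$, where $p$ runs over the good primes that do not divide $m\varphi(m)$.*

*Proof.* The extension $E'=E(\psi)$ of $E$ is Galois. It is unramified above these $p$, because the order of $\psi$ divides $\varphi(m)$. So the primes of $E'$ above $\mathfrak q$ that divide $\Theta_\psi$ have a product of absolute norm $(N\mathfrak q)^{\delta_p(\psi)[E':E]}$. By Proposition 2.4.2,
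$$[E':E]\sum_p\delta_p(\psi)\log p\ \le\ \log|N_{E'/\mathbb Q}\Theta_\psi|\ \le\ [E':\mathbb Q]\,C\log(mN).$$
Divide by $[E':E]$. ∎

Let $Q$ be large. Let $\mathcal P_Q$ be the set of good primes with
$$(\log Q)^2<p\le\exp\sqrt{\log Q}.$$
Put $\beta_p=|\mathcal X_p|/p^2$ and $\beta=\sum_{p\in\mathcal P_Q}\beta_p$. By (5) and partial summation,
$$\beta\gg\int_{(\log Q)^2}^{\exp\sqrt{\log Q}}\frac{dx}{x\log x\,\log\log x}-O(1)\gg\log\log\log Q.\tag{6}$$

For a character $\chi$ of $(\mathbb Z/q)^\times$, let $r(\chi)$ be the number of $p\in\mathcal P_Q$ such that $p$ divides $q$ exactly once and the factor of $\chi$ modulo $p$ lies in $\mathcal X_p$.

**Lemma 4.1.3.** *The number of primitive characters of conductor at most $Q$ with $r(\chi)<\beta/2$ is $O(Q^2/\beta)$.*

*Proof.* We use Turán's second moment method. Choose $q\le Q$ uniformly at random, and then choose a character of $(\mathbb Z/q)^\times$ uniformly at random. A prime $p\in\mathcal P_Q$ is counted by $r(\chi)$ with probability
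$$\frac1p\Big(1-\frac1p\Big)\frac{|\mathcal X_p|}{p-1}+O(1/Q)=\beta_p+O(1/Q).$$
Two distinct primes $p$ and $p'$ are both counted with probability $\beta_p\beta_{p'}+O(1/Q)$. Since $|\mathcal P_Q|^2\le Q$, the mean of $(r(\chi)-\beta)^2$ is $O(\beta)$.

So the event $r(\chi)<\beta/2$ has probability $O(1/\beta)$. Each primitive character of conductor at most $Q$ is drawn with probability at least $Q^{-2}$. ∎

### 4.2. The vanishing twists form a thin set

We now count the vanishing twists together with their factorisations.

**Theorem 4.2.1.** *If the good primes have positive lower density, the set of $\chi$ with $L(1/2,\chi)=0$ is thin.*

*Proof.* Let $\mathcal T$ be the number of triples $(p,\psi,\eta)$ such that

- $p\in\mathcal P_Q$ and $\eta\in\mathcal X_p$;
- $\psi$ has conductor $m\le Q/p$, and $p\nmid m$;
- $L(1/2,\psi\eta)=0$.

A character $\chi$ of conductor at most $Q$ with $L(1/2,\chi)=0$ gives $r(\chi)$ such triples. By Lemma 4.1.3, the number of these characters is at most $2\mathcal T/\beta+O(Q^2/\beta)$. By (6), it is enough to prove that
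$$\mathcal T\ll\beta Q^2/\sqrt{\log Q}.\tag{7}$$

We first discard two kinds of conductor. There are at most $Q$ characters with $m\le\sqrt Q$. For each $p$ they give at most $\beta_pp^2Q$ triples.

Next, if $p\mid\varphi(m)$, then $m$ has a prime factor congruent to $1$ modulo $p$. The number of such $m\le Q/p$ is at most
$$\sum_{a\le Q}\frac{Q/p}{ap}\ll \frac{Q\log Q}{p^2}.$$
Each of them is the conductor of at most $Q/p$ characters. So they give $O(\beta_pQ^2(\log Q)/p)$ triples. In view of the range of $p$, both contributions are acceptable in (7).

From now on, $m>\sqrt Q$ and $p\nmid m\varphi(m)$. Let $\delta'_p(\psi)$ be the measure of the set of $\mathfrak p\mid\mathfrak q$ at which $\psi_p(p)$ is congruent to an element of $\mathcal Z_p$. Since $p$ is good, the number of triples with given $p$ and $\psi$ is at most
$$|\mathcal X_p|\,\big(\delta_p(\psi)+\delta'_p(\psi)\big).$$

Consider the term $\delta'_p$. Let $o$ be the order of $p$ modulo $m$. It is prime to $p$, and
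$$o\ge\frac{\log m}{\log p}\ge\frac12\sqrt{\log Q}.$$
As $\psi$ runs over all characters of $(\mathbb Z/m)^\times$, the value $\psi_p(p)$ runs uniformly over the $o$-th roots of unity. These roots are distinct modulo every $\mathfrak p$. Hence the sum of $\delta_p'(\psi)$ over these $\psi$ is at most $d\varphi(m)/o$. Summing over $m\le Q/p$ and over $p$, this term contributes $O(\beta Q^2/\sqrt{\log Q})$.

For the term $\delta_p$ we fix $\psi$ and sum over $p$ first. We have $|\mathcal X_p|<p\le Q/m$ and $m\le Q/(\log Q)^2$. By Lemma 4.1.2 the contribution is
$$\ll\sum_{m\le Q/(\log Q)^2}\varphi(m)\,\frac Qm\,\log Q\ \le\ \frac{Q^2}{\log Q}.$$
This proves (7). ∎

## 5. Ordinary primes of newforms

This part supplies the ordinary primes needed for symmetric powers. It is independent of §§2–4 and has its own notation.

Let $f=\sum a_nq^n$ be a newform of even weight $k\ge4$, with coefficient field $E_f$. As is done for $\Delta$ in [Ord26], we bound the denominators of the numbers $a_n/n$ from below. We use an auxiliary function that is very small at one fixed prime $\ell$. The use of overconvergence as a source of such smallness is due to Calegari [Cal05].

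Let $N\ge5$ be a multiple of the level of $f$, and let $\ell\ge5$ be a prime that does not divide $N$. Put
$$h=\sum_{\ell\nmid n}a_nq^n,\qquad\Phi=\sum_{\ell\nmid n}\frac{a_n}nq^n .$$
Then $h$ is a cusp form of weight $k$ on $\Gamma=\Gamma_1(N\ell^2)$. Let $E_i$ be the Eisenstein series of level one and weight $i$, with constant term $1$.

For an integer $R\ge2$ and an even integer $T\ge2kR^2$, we consider the series
$$\Psi=\sum_{0\le r,s<R}g_{rs}\,\Phi^rE_2^s,\qquad g_{rs}\in M_{T-(k-2)r-2s}(\mathrm{SL}_2(\mathbb Z)).\tag{8}$$
Constants $C$ depend only on $f$, $N$ and $\ell$. Constants $C_R$ may also depend on $R$.

### 5.1. A zero estimate

We bound the order of vanishing of $\Psi$ by a Wronskian argument of Siegel–Shidlovsky type.

**Lemma 5.1.1.** *If the $g_{rs}$ are not all zero, then $\Psi\ne0$ and $\mathrm{ord}_q\Psi\le CR^2T$.*

*Proof.* Let $\gamma\in\Gamma$ have lower row $(c,d)$ with $c\ne0$. Put $x=-d/c$ and $Y=1/(\tau-x)=c/(c\tau+d)$. We have
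$$\Phi(\gamma\tau)=2\pi i\int_x^\tau h(z)(cz+d)^{k-2}dz .$$
Splitting the path at $i\infty$ gives
$$(c\tau+d)^{2-k}\Phi(\gamma\tau)=\Phi(\tau,Y)+J(x)Y^{k-2},$$
where
$$\Phi(\tau,Y)=2\pi i\int_{i\infty}^\tau h(z)\big(1+Y(z-\tau)\big)^{k-2}dz,\qquad J(x)=2\pi i\int_x^{i\infty}h(z)(z-x)^{k-2}dz .$$
The function $J$ is a non-zero multiple of $\sum_{\ell\nmid n}a_nn^{1-k}e^{2\pi inx}$. This series converges absolutely by Deligne's bound. So $J$ is continuous, periodic and non-constant on $\mathbb R$.

Together with the transformation law of $E_2$, this gives
$$(c\tau+d)^{-T}\Psi(\gamma\tau)=\mathcal Q(\tau,Y,J(x)),\tag{9}$$
where
$$\mathcal Q(\tau,Y,Z)=\sum_{r,s} g_{rs}(\tau)\big(\Phi(\tau,Y)+ZY^{k-2}\big)^r\Big(E_2(\tau)+\frac{6Y}{\pi i}\Big)^s .$$
This is a polynomial of degree less than $kR$ in $Y$ and less than $R$ in $Z$. Also $\mathcal Q(\tau,0,Z)=\Psi(\tau)$.

Suppose that $\Psi=0$, and fix $\tau$. The numbers $x$ that occur in (9) form a dense subset of $\mathbb R$, stable under $x\mapsto x+1$. By periodicity of $J$, the polynomial $\mathcal Q(\tau,Y,J(x))$ in $Y$ vanishes for each such $x$. Since $J$ takes infinitely many values on this set, $\mathcal Q(\tau,Y,Z)=0$ identically. The two brackets in $\mathcal Q$ are algebraically independent polynomials in $Y$ and $Z$. So all the $g_{rs}(\tau)$ vanish. This proves the first assertion.

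Now let $\Gamma$ act in weight $T-kR$. By (9), $\Psi|\gamma$ is a polynomial in $c$, $d$ and $J(x)$, whose coefficients are functions of $\tau$ alone. It is homogeneous of degree $kR$ in $(c,d)$ and has degree less than $R$ in $J(x)$. So the translates of $\Psi$ span a space of dimension $e\le R(kR+1)$.

Let $\mathcal W$ be the Wronskian of a basis of this space that contains $\Psi$. It is holomorphic and non-zero. Up to a character of $\Gamma$, it transforms with weight
$$T'=e(T-kR+e-1)\le CR^2T .$$
The function $\Psi$ is bounded by a constant times a power of $(1+|\tau|^2)/\mathrm{Im}\,\tau$. This property is preserved by the action of $\mathrm{SL}_2(\mathbb Z)$, by products and by derivatives. Hence at each cusp, with local parameter $q'$, the function $\mathcal W$ is $q'^{\,\alpha}$ times an invertible power series, with $\mathrm{Re}\,\alpha\ge0$. At infinity, the column of $\Psi$ gives $\mathrm{Re}\,\alpha\ge\mathrm{ord}_q\Psi$.

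Apply the residue theorem to the $\Gamma$-invariant form $d\log(\mathcal W^{12}/\Delta^{T'})$. It shows that the exponents $\alpha$ and the orders of the zeros of $\mathcal W$ add up to $T'[\mathrm{PSL}_2(\mathbb Z):\Gamma]/12$. Taking real parts gives the bound. ∎

### 5.2. Overconvergence and denominators

We show that the series (8) fall into few classes modulo a high power of $\ell$, and then apply the pigeonhole principle.

Fix a place of $E_f$ above $\ell$. Let $\mathcal O$ be the ring of integers of the completion, and normalise the valuation by $\mathrm{val}(\ell)=1$. Put $\theta=q\,d/dq$. Let $M^\dagger_\kappa$ be the space of overconvergent forms of weight $\kappa$ and tame level $\Gamma_1(N)$ over $\mathcal O[1/\ell]$. We use three known facts.

(a) The operator $\theta^{k-1}$ maps $M^\dagger_{2-k}$ to $M^\dagger_k$, with finite dimensional cokernel. The operators $U_\ell$ and $V_\ell:q\mapsto q^\ell$ act on this cokernel [Col96, §§4–5].

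(b) The operator $\theta-\kappa E_2/12$ maps $M_\kappa^\dagger$ to $M^\dagger_{\kappa+2}$ [CGJ95].

(c) Each element of $M_\kappa^\dagger$ has an expansion $\sum_{i\ge0}b_iE_{\ell-1}^{-i}$. Here $b_i$ is a classical form of weight $\kappa+i(\ell-1)$ on $\Gamma_1(N)$, whose $q$-expansion has valuation at least $\rho i-O(1)$ for some $\rho>0$ [Kat73, §2.6].

**Lemma 5.2.1.** *There is $\rho>0$, depending only on $f$, $N$ and $\ell$, with the following property. Let $I\ge T$ be an integer. As the $g_{rs}$ run over the forms with coefficients in $\mathbb Z$, the series $\Psi$ lie in at most $\exp(CRI^2)$ classes modulo $\ell^{\lfloor\rho I\rfloor-C_R}\mathcal O[[q]]$.*

*Proof.* We have $U_\ell V_\ell=1$, so $V_\ell U_\ell=1$ on the cokernel in (a). Hence $h=(1-V_\ell U_\ell)f$ is equal to $\theta^{k-1}G$ for some $G\in M^\dagger_{2-k}$. By (b) and the relation $12\theta E_2=E_2^2-E_4$,
$$\Phi=\theta^{k-2}G=\sum_{a=0}^{k-2}G_aE_2^a,\qquad G_a\in M^\dagger_{k-2-2a}.$$

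Choose one $\rho$ that works in (c) for all the $G_a$. The same $\rho$ works for their products. Thus each $\Phi^rE_2^s$ is a polynomial in $E_2$ of degree less than $kR$. Its coefficients have expansions as in (c), with valuations at least $\rho i-C_R$. Truncating these expansions at $i=I$, we get
$$\ell^{C_R}E_{\ell-1}^I\Psi\ \in\ \sum_{a<kR}b'_aE_2^a+\ell^{\lfloor\rho I\rfloor}\mathcal O[[q]].$$
Here $b'_a$ is a classical form on $\Gamma_1(N)$ of weight $T-2a+I(\ell-1)$, with coefficients in $\mathcal O$.

For each $a$, these forms make up an $\mathcal O$-module of rank at most $CI$. So each $b_a'$ has at most $\exp(CI^2)$ possible reductions. Finally, $E_{\ell-1}$ is a unit of $\mathcal O[[q]]$. ∎

**Proposition 5.2.2.** *The primes $p$ for which $a_p$ is a unit at some place above $p$ have positive lower density.*

*Proof.* Let $\mathcal P$ be this set, together with the primes that divide $N$ or ramify in $E_f$. If $p\notin\mathcal P$, then $p\mid a_p$. The Hecke recursion then gives $p^i\mid a_{p^i}$ for all $i$.

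Let $D_X$ be the product over $p\in\mathcal P$ of the largest power of $p$ that is at most $X$. Then $D_Xa_n/n$ is integral for all $n\le X$, and
$$\log D_X\le|\mathcal P\cap[1,X]|\,\log X .$$
So it is enough to show that $\log D_X\gg X$ for all large $X$.

Let $B$ be a large integer, and put $R=B^3$ and $I=BT$. Take $T$ large in terms of $B$. Write each $g_{rs}$ in the basis of monomials $\Delta^aE_4^{a'}E_6^{a''}$ with $a''\in\{0,1\}$. This basis has at least $T/13$ elements. Allowing integer coordinates in $[0,e^T]$ gives at least $\exp(B^6T^2/13)$ families $(g_{rs})$.

By Lemma 5.2.1, the corresponding series lie in at most $\exp(CB^5T^2)$ classes. If $B$ is large, two of them lie in the same class. Their difference is a series $\Psi$ of the form (8). Its coordinates are not all zero and are bounded by $e^T$, and all its coefficients have valuation at least $\rho BT-C_R$.

By Lemma 5.1.1, $\Psi$ has a non-zero coefficient $c$ of index at most $X=CR^2T$. We bound the conjugates of $c$ by Cauchy's formula on the line $\mathrm{Im}\,\tau=R^{-2}$. On this line, each monomial of weight at most $T$ is bounded by $(CR^2)^T$. The conjugates of the series $\Phi^rE_2^s$ are bounded by $C_R$. So for $T$ large, every conjugate of $c$ has absolute value at most
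$$e^{2\pi X/R^2}\,C_R\,T\,e^T(CR^2)^T\le\exp(CT\log B).$$

The number $D_X^Rc$ is a non-zero algebraic integer. Its norm is at least as large as its $\ell$-part, so
$$(\rho BT-C_R)\log\ell\le[E_f:\mathbb Q]\,\big(R\log D_X+CT\log B\big).$$
Now fix $B$ so large that $\rho B\log\ell>2[E_f:\mathbb Q]\,C\log B$. We obtain $\log D_X\gg T$ for all large even $T$, where $X$ is a fixed multiple of $T$. Since $D_X$ increases with $X$, this proves the proposition. ∎

## 6. Non-vanishing of central values

This last part deduces the theorem of the introduction and some related statements.

### 6.1. The corollaries

In each case we check that the good primes have positive lower density.

**Corollary 6.1.1.** *Let $F$ be any number field, and let $\Pi$ be a unitary cuspidal representation of $\mathrm{GL}_2$ over $F$, of parallel even weight $k\ge4$. Then the set of $\chi$ with $L(1/2,\Pi\otimes\chi)=0$ is thin.*

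*Proof.* By Proposition 3.3.1, every large prime that splits completely in $F$ is good. These primes have positive density, so Theorem 4.2.1 applies. ∎

**Corollary 6.1.2.** *Let $\Pi$ and $\Sigma$ be unitary cuspidal representations of $\mathrm{GL}_{n+1}$ and $\mathrm{GL}_n$ over a number field. Suppose that $\Pi\boxtimes\Sigma$ is cohomological, with a weight of width at least $2$. Suppose also that its ordinary primes have positive lower density. Then the set of $\chi$ with $L(1/2,\Pi\times\Sigma\otimes\chi)=0$ is thin.*

*Proof.* By Proposition 3.2.2, every large ordinary prime is good, with $\mathcal Z_p$ empty. Apply Theorem 4.2.1. ∎

**Corollary 6.1.3.** *Let $f$ be a newform of even weight $k\ge6$, and let $n\ge1$. Then the set of $\chi$ with $L(1/2,\mathrm{Sym}^{2n-1}f\otimes\chi)=0$ is thin.*

*Proof.* Suppose first that $f$ has complex multiplication. Then $L(s,\mathrm{Sym}^{2n-1}f)$ is a product of $L$-functions of newforms, of the even weights $(2i-1)(k-1)+1$ with $1\le i\le n$. Corollary 6.1.1 applies to each factor.

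Suppose now that $f$ has no complex multiplication. By Newton and Thorne [NT21], all its symmetric powers are cuspidal automorphic. Take $\Pi=\mathrm{Sym}^nf$ and $\Sigma=\mathrm{Sym}^{n-1}f$, in the unitary normalisation. Let $\varrho$ be half the sum of the positive roots of $G$.

The infinitesimal character of $\pi=\Pi\boxtimes\Sigma$ is $(k-1)\varrho$. So $\pi$ is cohomological for the representation $V$ of highest weight $(k-2)\varrho$ [Clo90, Lemme 3.14]. Put $w=k/2-1\ge2$. The two components of this highest weight are
$$w(n,n-2,\dots,-n)\qquad\text{and}\qquad w(n-1,n-3,\dots,1-n).$$
The second is self-dual, and it interlaces the first after a shift by any $j$ with $|j|\le w$. By the branching law, $V$ has width at least $w$.

Let $p\nmid N$, and suppose that $a_p(f)$ is a unit at $\mathfrak p$. We check that $a_p(\pi)$ is a unit at $\mathfrak p$. Write $t=\lambda(p)$. The Satake isomorphism [Gro98, §3] expresses the eigenvalue of $K_ptK_p$ as
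$$\sum_{\lambda'\le\lambda}d_{\lambda'}\,p^{\langle\varrho,\lambda'\rangle}\,\mathrm{tr}(s_p\mid\widehat V_{\lambda'}),\qquad d_{\lambda'}\in\mathbb Z,\quad d_\lambda=1 .$$
Here $\lambda'$ is dominant, $\widehat V_{\lambda'}$ is the representation of the dual group with highest weight $\lambda'$, and $s_p$ is the Satake parameter of $\pi_p$.

The unitary Satake parameters of $f$ have valuations $\pm(k-1)/2$. So we can order $s_p$ in such a way that $\lambda''(s_p)$ has valuation $-(k-1)\langle\varrho,\lambda''\rangle$ for every weight $\lambda''$. Also $\mu=(k-2)\langle\varrho,\lambda\rangle$. A weight $\lambda''$ of $\widehat V_{\lambda'}$ therefore contributes to $a_p(\pi)$ an integer multiple of a number of valuation
$$(k-2)\langle\varrho,\lambda-\lambda''\rangle+\langle\varrho,\lambda'-\lambda''\rangle .$$
This valuation is positive unless $\lambda''=\lambda'=\lambda$, and that single term is a unit. So $p$ is ordinary for $\pi$.

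By Proposition 5.2.2, Corollary 6.1.2 applies to $\pi$. If $\epsilon$ is the central character of $f$, the Clebsch–Gordan formula gives
$$L(s,\Pi\times\Sigma\otimes\chi)=\prod_{i=1}^nL(s,\mathrm{Sym}^{2i-1}f\otimes\epsilon^{n-i}\chi).$$
All the factors are entire. So the factor with $i=n$ is non-zero at $1/2$ whenever the product is. ∎

**Corollary 6.1.4.** *Let $\lambda$ be a unitary Hecke character of a CM field. Suppose that its component at every infinite place is $(z/|z|)^{\pm a}$, for a fixed odd integer $a\ge3$. Then the set of $\chi$ with $L(1/2,\lambda\otimes\chi)=0$ is thin.*

*Proof.* The automorphic induction of $\lambda$ to the maximal totally real subfield is cuspidal, of parallel weight $a+1$. Apply Corollary 6.1.1. ∎

**Remark 6.1.5.** A finite union of thin sets is thin. So any finite collection of the $L$-functions above is simultaneously non-zero at the centre for almost all twists.

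The width hypothesis serves only to provide a non-central critical point for §3, and ordinarity serves only to control an Euler factor. In our setting, the expectation recalled in §1.1 takes the following form.

**Conjecture 6.1.6.** *The conclusion of Corollary 6.1.2 holds with no hypothesis on the width or on the ordinary primes.*
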